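\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fd}{\mathfrak d}
\newcommand{\sfg}{\mathsf g}
\newcommand{\sfe}{\mathsf e}
\newcommand{\sfs}{\mathsf s}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
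\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Stab}{Stab}
\allowdisplaybreaks

\title{A Lagrangian parametrization of square roots of the different,\\ and the mean $2$-torsion in class groups of fields defined by binary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We give a $\GL_2$-equivariant bijection between square roots of the inverse different of rings defined by binary forms and Lagrangians attached to unimodular lattices. We use it to determine, unconditionally and in every degree $n\ge3$, the average size of the $2$-torsion in the class groups and narrow class groups of number fields defined by binary $n$-ic forms. The leading coefficient may be fixed or may vary in a range growing at any rate. The ring defined by the form need not be maximal, and $2$ may ramify arbitrarily. One formula covers all these cases, and it separates genus theory from the anomaly first observed for monogenic fields.
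\end{abstract}

\section{Introduction}

\subsection{The parametrization}

Hecke proved that the different of a number field is a square in its class group \cite[Theorem 176]{Hecke}. Let $F=\sum f_ix^{n-i}y^i$ be a primitive integral binary form of degree $n\ge3$ with discriminant $\Delta(F)\neq0$. Let $R_F$ be the coordinate ring of its zero scheme in $\mathbb P^1_\Z$, and let $K_F=R_F\otimes\Q$. Swaminathan \cite[Theorem 1]{Sw} attached an orbit of pairs of symmetric matrices to each square root of the inverse different of $R_F$. His construction singles out the coefficient $f_0$, and its image is described by congruences modulo $f_0^{n-1}$. Our first result removes both features.

For $\alpha\in K_F^\times$, let $q_\alpha$ be the bilinear form $\Tr(\alpha uv)$ on $K_F$. A \emph{square root of the inverse different} is a pair $(I,\alpha)$, where $I$ is a fractional ideal of $R_F$ that is self-dual for $q_\alpha$. We identify $(I,\alpha)$ with $(\kappa I,\kappa^{-2}\alpha)$. For invertible $I$, the condition says that $\alpha I^2$ is the inverse different.

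If $L$ is a unimodular symmetric bilinear lattice of rank $n$, then $L\oplus L$ carries the symplectic form $\langle u,v'\rangle-\langle v,u'\rangle$. A \emph{Lagrangian} is an isotropic direct summand $\Lambda\subset L\oplus L$ of rank $n$. Its projections $\pi_1,\pi_2\colon\Lambda\to L$ define a binary form $F_\Lambda=\det(x\pi_1-y\pi_2)$, up to a unit.

\begin{theorem}\label{param}
The square roots of the inverse different of $R_F$ are in natural bijection with the isomorphism classes of pairs $(L,\Lambda)$ such that $F_\Lambda=F$ up to a unit. The bijection is $\GL_2$-equivariant and holds over every principal ideal domain of characteristic $0$.
\end{theorem}

Counting square roots thus becomes a matter of counting rational points of the Lagrangian Grassmannian modulo finitely many arithmetic orthogonal groups.

\subsection{Relation to earlier work}

Bhargava \cite{Bh} found the mean of $\#\Cl[2]$ for cubic fields. Bhargava, Hanke, and Shankar \cite{BHS} discovered that it increases when the leading coefficient of the cubic form is fixed. In higher degree, upper bounds were proved by Ho, Shankar, and Varma \cite{HSV} for odd $n$ with all coefficients varying, and by Siad \cite{Si1,Si2} for monic forms. Both works use Wood's parametrization \cite{Wo2}. Swaminathan \cite[Theorems 2--6]{Sw} proved upper bounds for every $n$ and every fixed $f_0$.

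These bounds for fields of degree $n\ge4$ concern forms with $R_F$ maximal, and they are shown to be sharp only under a conjectural tail estimate. Those of \cite{Si2,Sw} also require $2$ to be unramified. For even $n$ and varying $f_0$, conditionally sharp upper bounds are announced in \cite[\S1.5]{Sw}. Bhargava, Shankar, and Swaminathan \cite{BSS,BSS2} prove closely related upper bounds for $n=4$, and we know of no published bound for even $n\ge6$. The results below are unconditional equalities, and they have none of these restrictions.

\subsection{Main results on class group distributions}

\subsubsection{Notation and setup}

Fix $n\ge3$ and a signature $(r_1,r_2)$. Fix a bounded semialgebraic set $\Omega\subset\R^{n+1}$ of separable real forms of that signature. A collection $\Sigma=(\Sigma_p)_p$ of sets of $p$-adic forms is \emph{acceptable} if each $\Sigma_p$ is a union of residue classes modulo a power of $p$, and if for large $p$ it contains every form with $p^2\nmid\Delta$. For real $Y,Z\ge1$, let $\cF$ be the set of primitive irreducible integral forms $F$ that lie in every $\Sigma_p$ and satisfy
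\begin{equation}\label{region}
\Big(\frac{f_0}{Y},\frac{f_1}{YZ},\dots,\frac{f_n}{YZ^n}\Big)\in\Omega .
\end{equation}
Put $N=n(n+1)/2$, $X=YZ$, and $W=Y^{n+1}Z^N$. Then $\#\cF\ll W$.

For $F\in\cF$, write $f=F(x,1)$ and $K=K_F=\Q(\theta)$, where $f(\theta)=0$. Let $\fd$ be the different of $K$. We count $1$ as a fundamental discriminant, and we define:
\begin{itemize}
\item $\sfg(F)$, resp.\ $\sfg^+(F)$: the number of fundamental discriminants $D$ such that $K(\sqrt D)/K$ is unramified at all places, resp.\ at all finite places;
\item $\sfe(F)$: the number of squarefree $d\ge1$ such that $d\cO_K$ is the square of an ideal;
\item $\sfs(F)$: the number of squarefree $d\ge1$ such that $df'(\theta)\fd$ is the square of a fractional ideal.
\end{itemize}
All four are determined by local data. We have $\sfs\in\{0,\sfe\}$ and $\sfg\le\sfg^+\le2\sfe$. For odd $n$, we have $\sfg=\sfg^+=\sfe=1$.

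\subsubsection{Statements of results, part $(i)$: the general formula}

\begin{theorem}\label{main}
As $X\to\infty$, uniformly in $Y,Z\ge1$, we have
\[
\sum_{F\in\cF}\#\Cl(K_F)[2]=\sum_{F\in\cF}\Big(\sfg(F)+2^{1-r_1-r_2}\big(\sfe(F)+\sfs(F)\big)\Big)+o(W).
\]
If $r_1>0$, we also have
\[
\sum_{F\in\cF}\#\Cl^+(K_F)[2]=\sum_{F\in\cF}\Big(\sfg^+(F)+2^{-r_2}\sfe(F)+2^{1-\lceil n/2\rceil}\sfs(F)\Big)+o(W).
\]
\end{theorem}

We evaluate these sums for families of two types.
\begin{itemize}
\item[(I)] \emph{Fixed leading coefficient $f_0$.} Here $Y=|f_0|$ and $Z\to\infty$, and $\Omega$ is a set of positive $n$-dimensional volume consisting of forms with leading coefficient $f_0/|f_0|$.
\item[(II)] \emph{Varying leading coefficient.} Here $\vol\Omega>0$ and $Y\to\infty$, and $Z\ge1$ is arbitrary. The ordering by $\max|f_i|$ has $Z=1$.
\end{itemize}
We assume that each $\Sigma_p$ contains a primitive form, with leading coefficient $f_0$ in type (I). We write $\Avg$ for the limiting average over $\cF$.

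In \cite{Sw}, forms are counted modulo $x\mapsto x+y$ by a translation-invariant height $\mathrm H$. The conditions $\mathrm H(F)<Z$ and $0\le f_1<|f_0|Z$ define a family of type (I) that contains each class $Z/n+O(1)$ times. Theorem~\ref{main} therefore shows that the bounds in \cite[Theorems 3--6]{Sw} are equalities; see \S\ref{final}.\footnote{The even-degree constants in the arXiv version of \cite{Si2} differ from those in \cite{Sw}. Ours agree with \cite{Sw}.}

\subsubsection{Statements of results, part $(ii)$: even degree}

In type (II), put $\rho_p=(1+p^{-1}+p^{-2})^{-1}$. In type (I), put $\rho_p=(1+p^{-1})^{-1}$ if $p^2\nmid f_0$, and $\rho_p=0$ otherwise. Let $\rho(D)=\prod_{p\mid D}\rho_p$.

\begin{corollary}\label{even}
Let $n\ge4$ be even. In either type, the average over all forms with $R_F$ maximal is
\[
\Avg\#\Cl(K_F)[2]=\sum_D\frac{\rho(D)}{|D|^{n/2}}+2^{2-r_1-r_2}\prod_p\Big(1+\frac{\rho_p}{p^{n/2}}\Big).
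\]
Here $D$ runs over all fundamental discriminants if $r_1=0$, and over the positive ones if $r_1>0$. For $r_1>0$, the same formula gives $\Avg\#\Cl^+(K_F)[2]$ once we allow both signs of $D$ and replace $2^{2-r_1-r_2}$ by $2^{-r_2}+2^{1-n/2}$.
\end{corollary}

\subsubsection{Statements of results, part $(iii)$: odd degree}

\begin{corollary}\label{odd}
Let $n\ge3$ be odd. In type \textup{(I)}, write $|f_0|=m^2k$ with $k$ squarefree. The average over all forms with $R_F$ maximal is
\[
\Avg\#\Cl(K_F)[2]=1+2^{1-r_1-r_2}\Big(1+\prod_{p\mid k}\frac1{p^{(n-3)/2}(p+1)}\Big).
\]
In type \textup{(II)}, the average is $1+2^{1-r_1-r_2}$ for every acceptable $\Sigma$, however slowly $Y$ grows.
\end{corollary}

The first value is the bound of \cite[Theorem 2]{Sw}. For even $k$ it is not attained if the forms ramified at $2$ are left out.

\subsection{Comparison with class group heuristics}

The predicted mean of $\#\Cl[2]$ for $S_n$-fields is $1+2^{1-r_1-r_2}$. For odd $n$ this is due to Cohen, Lenstra, Martinet, and Malle. For even $n$ and fields with $\sfe=1$ it is due to Breen \cite{Br}; see \cite[\S1.5]{Sw}. Theorem~\ref{main} shows that, when $\sfe=1$, the whole deviation from this value comes from $\sfs$.

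In even degree, maximality of $R_F$ forces $\sfs=\sfe$, so the anomaly persists when $f_0$ varies. On the other hand, non-maximality at a single prime can remove it, even for monic forms.

\begin{corollary}\label{breen}
Let $n\ge3$, and let $\ell$ be an odd prime, with $\ell\nmid f_0$ in type \textup{(I)}. Consider the forms such that $\ell^2\,\|\,\Delta$, such that $F$ has $n-1$ distinct roots over $\overline{\mathbb F}_\ell$, and such that $p^2\nmid\Delta$ for all $p\ne\ell$. In either type these forms have positive density, and over them
\[
\Avg\#\Cl(K_F)[2]=1+2^{1-r_1-r_2}.
\]
\end{corollary}

This confirms, for the first moment, Swaminathan's expectation that the anomaly is tied to a distinguished square root of the different. Related explanations are the spin structures of Siad and Venkatesh, described in \cite[\S1.3]{BSS2}, and the Hecke reciprocity of Shnidman and Siad \cite{ShS}. We do not determine any higher moment.

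\subsection{Method of proof}

In \S\ref{s2} we prove Theorem~\ref{param} and express class group torsion in terms of lattices. In \S\ref{s3} we compute the local masses. The use of Weil indices lets us treat all $2$-adic algebras at once.

In \S\ref{s4} we count orbits. We use Bhargava's averaging method \cite{Bh}, and we fix the quadratic form as in \cite{BHS}. The description of Swaminathan's congruences by minors, and the idea of using equidistribution modulo $f_0$, come from \cite{BSS}. We cut off the cusp in the spirit of \cite{BG}, but with Schubert cells in place of coordinate subspaces. This gives a bound that is uniform in $Y$ and $Z$.

For the sieve we follow Bhargava's principle \cite{Bh2} of converting weak divisibility of $\Delta$ by $p^2$ into a condition of codimension $2$ modulo $p$. The group action does not achieve this here, but Hecke's theorem does. It supplies $2^{r_1+r_2}\#\Cl(K)[2]$ unimodular lattices stable under $\cO_K$, and all of them degenerate modulo each large prime at which $R_F$ is not maximal.

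\section{Orbit parametrization}\label{s2}

\subsection{Rings associated to binary forms}

Let $R$ be a principal ideal domain of characteristic $0$. Let $F$ be primitive and separable over $R$, with $f_0\ne0$. We use the following facts; see \cite{Wo1} and \cite[\S2.1]{Sw}. The ring $R_F$ has discriminant $\Delta(F)$ and basis $1,\zeta_1,\dots,\zeta_{n-1}$, where $\zeta_i=f_0\theta^i+\dots+f_{i-1}\theta$. The fractional ideal $J=R_F+\theta R_F$ is invertible of norm $f_0^{-1}$. The inverse different of $R_F$ is $f'(\theta)^{-1}J^{n-2}$.

\subsection{Construction of the bijection}

\begin{proof}[Proof of Theorem~\ref{param}]
Let $(\xi:\eta)\in\mathbb P^1(K_F)$ be the tautological zero of $F$. Send $(I,\alpha)$ to
\[
L=(I,q_\alpha),\qquad \Lambda=\{(u,v)\in I\oplus I:\eta v=\xi u\}.
\]
This commutes with $\GL_2(R)$, so we may assume that $f_0\ne0$.

A Lagrangian with $F_\Lambda(1,0)\neq0$ is the graph of a self-adjoint operator $T$ defined over the fraction field, and
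\[
F_\Lambda=\den(T)\det(x-yT),\qquad \den(T):=[L:L\cap T^{-1}L].
\]
The Pl\"ucker coordinates of $\Lambda$ are coprime, and they are $\pm\den(T)$ times the minors of $T$, including the empty minor $1$. So $\den(T)$ is the least common denominator of these minors.

A nondegenerate quadratic space with a self-adjoint operator of characteristic polynomial $f/f_0$ is free of rank one over $K_F$. It is therefore isomorphic to some $(K_F,q_\alpha,\theta)$, and the isomorphisms between such triples are multiplications by elements of $K_F^\times$. It remains to show that a lattice $L\subset K_F$ is an $R_F$-module if and only if $\den(\theta)=f_0$ up to a unit.

If $L$ is an $R_F$-module, then $L\cap\theta^{-1}L=J^{-1}L$. This has index $f_0$ in $L$, because $J$ is principal locally on $R$. Conversely, suppose that $\den(\theta)=f_0$. Then the matrix
\[
f_0\operatorname{adj}(x-\theta)=\frac{f(x)}{x-\theta}=f_0x^{n-1}+\sum_{i=1}^{n-1}(\zeta_i+f_i)x^{n-1-i}
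\]
is integral, since its coefficients are $f_0$ times integer combinations of minors. So each $\zeta_i$ preserves $L$.
\end{proof}

\subsection{Preliminaries on counting $2$-torsion classes}

Let $F$ be primitive and irreducible over $\Z$. Put
\[
H(F)=\{\alpha\in K^\times/K^{\times2}:\alpha\fd\text{ is the square of a fractional ideal}\}.
\]
For each $\alpha\in H(F)$ there is a unique $\cO_K$-ideal $L_\alpha$ that is self-dual for $q_\alpha$. Thus $H(F)$ parametrizes the pairs $(L,\Lambda)$ in which $L$ is stable under $\cO_K$. Each such pair has automorphism group $\{\pm1\}$.

Let $\mathcal X$ be the group of characters of $\Cl^+(K)$ of order dividing $2$. Suppose that $\chi\in\mathcal X$ ramifies at $k(\chi)$ real places. For $\sigma\in\{\pm1\}^{r_1}$, let $\chi(\sigma)$ be the product of the $\sigma_v$ over those places. The root number of $L(s,\chi)$ is $i^{-k(\chi)}\chi(\fd)$. It equals $1$, because $L(s,\chi)$ is a Dedekind zeta function or a quotient of two. This gives the classical refinement of Hecke's theorem:
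\begin{equation}\label{hecke}
\chi(\fd)=i^{k(\chi)}.
\end{equation}
Put $\omega=e^{\pi i/4}$, $\gamma_\sigma=\omega^{\sum\sigma_v}$, and $t_\chi(\sigma)=2^{r_2}\chi(\fd)\chi(\sigma)$. If $\alpha$ has signs $\sigma$, then $q_\alpha$ has signature $\sum\sigma_v$. Since $\sum_\sigma\gamma_\sigma\chi(\sigma)=2^{r_1/2}i^{k(\chi)}$, equation \eqref{hecke} gives
\begin{equation}\label{tsum}
\sum_\sigma t_\chi(\sigma)=2^{r_1+r_2}\mathbf 1_{k(\chi)=0},\qquad\sum_\sigma\gamma_\sigma t_\chi(\sigma)=2^{n/2}.
\end{equation}

\begin{lemma}\label{class}
We have $\#H(F)=2^{r_1+r_2}\#\Cl(K)[2]$ and $\sum_{\alpha\in H(F)}\gamma_{\operatorname{sgn}\alpha}=2^{n/2}\#\Cl^+(K)[2]$.
\end{lemma}

\begin{proof}
By \eqref{tsum}, it suffices to show that $H(F)$ has $\sum_{\chi\in\mathcal X}t_\chi(\sigma)$ elements with signs $\sigma$. Let $\Sel(K)\subset K^\times/K^{\times2}$ be the group of classes with all valuations even. It is an extension of $\Cl(K)[2]$ by $\cO_K^\times/\cO_K^{\times2}$, and $H(F)$ is either empty or a coset of it.

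The signs $\sigma$ occur in $H(F)$ exactly when $\chi(\fd)\chi(\sigma)=1$ for all $\chi$. So the two functions of $\sigma$ have the same support, and each is constant on it. By \eqref{tsum}, the second has total $2^{r_1+r_2}\#\Cl(K)[2]=\#\Sel(K)$. Hence $H(F)$ is nonempty, and the totals agree.
\end{proof}

\section{Orbits over arithmetic rings and fields}\label{s3}

\subsection{Local masses}

Let $F$ be primitive and separable over $\Z_p$, with algebra $K_p$ and maximal order $\cO_p$. Define $H_p(F)$ and $L_\alpha$ as above. The set $H_p(F)$ is a coset of $\cO_p^\times/\cO_p^{\times2}$, so it has $|2|_p^{-n}\#K_p^\times[2]$ elements. We write $\E$ for the mean over it. For a symmetric matrix $A\in\GL_n(\Z_p)$, put
\[
m_p(A,F)=\frac{2\,\#\{\alpha\in H_p(F):L_\alpha\simeq A\}}{\#K_p^\times[2]}=2|2|_p^{-n}\,\E\,\mathbf 1_{L_\alpha\simeq A}.
\]
Set $m_p=0$ for imprimitive or inseparable forms. Call $p$ \emph{evenly ramified} if $p\cO_p=\mathfrak b^2$ for an ideal $\mathfrak b$. This forces $p^2\mid\Delta$. For odd $p$ we have
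\begin{equation}\label{mp}
m_p(A,F)=\begin{cases}1+\Big(\dfrac{(-1)^{n/2}\det A}{p}\Big)&\text{if $p$ is evenly ramified,}\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Indeed, $L_\alpha$ is then determined by $\det q_\alpha=\mathrm N(\alpha)\operatorname{disc}K_p$. The norm $\cO_p^\times\to\Z_p^\times/\Z_p^{\times2}$ is onto unless $p$ is evenly ramified. In that case $\mathfrak bL_\alpha/pL_\alpha$ is isotropic of dimension $n/2$, so $\det q_\alpha=(-1)^{n/2}$ up to squares.

Now let $F$ be primitive and irreducible over $\Z$. For $\sigma\in\{\pm1\}^{r_1}$, define
\[
\mu_\sigma(F)=2^{2-r_1-r_2}\sum_A\prod_pm_p(A,F),
\]
where $A$ runs over the genera of unimodular lattices of rank $n$ and signature $\sum\sigma_v$.

\begin{proposition}\label{mass}
Let $D$ run over the discriminants counted by $\sfg^+(F)$, and let $\chi_D\in\mathcal X$ correspond to $K(\sqrt D)$. Then
\[
\mu_\sigma(F)=\sum_Dt_{\chi_D}(\sigma)+2^{-r_1/2}\sfe(F)(\gamma_\sigma+\bar\gamma_\sigma).
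\]
\end{proposition}

\begin{proof}
Let $\psi=\prod\psi_v$ be the standard character of $\mathbb A/\Q$, with $\psi_\infty(x)=e^{2\pi ix}$. Let $\gamma_v(q)$ be the Weil index of $u\mapsto\psi_v(q(u,u))$. We use these properties \cite{We1}. The index is multiplicative in orthogonal sums, and $\gamma_v(ab)\gamma_v(1)=\gamma_v(a)\gamma_v(b)(a,b)_v$. It equals $\omega^{\operatorname{sig}q}$ at infinity, and $1$ for unimodular forms at odd primes. For rational $q$, we have $\prod_v\gamma_v(q)=1$. For a given rank and determinant, $\gamma_p$ is a constant multiple of the Hasse invariant.

The genera in question have determinant $d=(-1)^{r_2}\prod\sigma_v$, and $\gamma_\sigma^2=di^n$. They all lie in one rational space $\langle\pm1,\dots,\pm1\rangle$. So they correspond to the classes of unimodular $\Z_2$-lattices with determinant $d$ and $\gamma_2=\bar\gamma_\sigma$. Detecting these two conditions by characters, we get
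\begin{equation}\label{expand}
\mu_\sigma(F)=2^{r_2}\prod_{p>2}m_p\cdot\sum_{t\in\{\pm1,\pm2\}}\E\Big[(t,d\det q_\alpha)_2\big(1+\gamma_\sigma\gamma_2(q_\alpha)\big)\Big].
\end{equation}

Consider first the term $1$ in the last bracket. For odd $p$ we have $m_p=1+\E(p,d\det q_\alpha)_p$. So this term contributes
\[
2^{r_2}\sum_D\prod_p\E(D,d\det q_\alpha)_p,
\]
where $D$ runs over all fundamental discriminants. The character $\alpha\mapsto(D,\mathrm N\alpha)_p$ is trivial on $\cO_p^\times$ exactly when $K(\sqrt D)/K$ is unramified above $p$. Hence only the $D$ counted by $\sfg^+$ survive. For these, Hilbert reciprocity shows that the product is $\chi_D(\fd)(D,d\operatorname{disc}K)_\infty=\chi_D(\fd)\chi_D(\sigma)$.

For the other term, we claim that
\begin{equation}\label{weilmean}
\E\,\gamma_2(q_{t\alpha})=\begin{cases}2^{-n/2}&\text{if $t\cO_2$ is a square,}\\0&\text{otherwise.}\end{cases}
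\end{equation}
We work in one field factor of $K_2$, with prime $\mathfrak p$ and self-dual measure. For large $j$,
\[
\gamma_2(q_\beta)=|2\beta|^{1/2}\int_{\mathfrak p^{-j}}\psi_2(\Tr\beta x^2)\,dx.
\]
Average over the unit multiples of $\beta$. The integrand becomes $1$, $-1/(\mathrm N\mathfrak p-1)$, or $0$, according as $v_{\mathfrak p}(\beta x^2\fd)$ is $\ge0$, equal to $-1$, or $<-1$. If $v_{\mathfrak p}(\beta\fd)$ is odd, the two nonzero contributions cancel. If $\beta\fd=\mathfrak a^{-2}$, the mean is $|2\beta|^{1/2}\vol(\mathfrak a)=|2|^{1/2}$. The product over the factors gives \eqref{weilmean}.

Next, $(t,\det q)_2\gamma_2(q)=\gamma_2(tq)\big(\gamma_2(1)/\gamma_2(t)\big)^n$. The product formula gives $\gamma_2(t)=\omega^{-\operatorname{sgn}t}$ for $t=\pm1,\pm2$. Let $e_2$ be $2$ if $2$ is evenly ramified, and $1$ otherwise. The second term of \eqref{expand} then equals
\[
2^{r_2-n/2}\gamma_\sigma\big(1+d(-i)^n\big)e_2\prod_{p>2}m_p=2^{-r_1/2}(\gamma_\sigma+\bar\gamma_\sigma)e_2\prod_{p>2}m_p.
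\]
If $n$ is even and $\gamma_\sigma+\bar\gamma_\sigma\ne0$, then $d=(-1)^{n/2}$. So by \eqref{mp} we may replace $e_2\prod m_p$ by $\sfe(F)$ in all cases.
\end{proof}

\subsection{Orbits over $\Z_p$}

Let $V$ be the space of symmetric $n\times n$ matrices, so that $\dim V=N$. For $c\ge1$, let $V_c$ be the set of $B\in V(\Q)$ with $\den(B)=c$. Let $V_{c,p}\subset V(\Q_p)$ be its local analogue. The number $d_c=\#(V_c/V(\Z))$ is multiplicative in $c$, and $\vol V_{c,p}=d_{p^k}$ if $p^k\,\|\,c$.

\begin{lemma}\label{dc}
We have $d_p=p^n-1$. Moreover $\sum_{c\le C}d_c\ll C^{n+1}$, and the multiples of a prime power $p^k$ contribute $O(C^{n+1}p^{-k})$ to this sum.
\end{lemma}

\begin{proof}
There are $p^n-1$ symmetric matrices of rank one over $\mathbb F_p$. In general, a class of denominator $p^k$ is determined by a quotient of $\Z^n$ of order $p^k$ together with a symmetric pairing on it. There are $O(p^{\sum(n+1-2i)k_i})$ quotients of type $k_1\ge\dots\ge k_n$, and each has $p^{\sum ik_i}$ pairings. Summing over types gives $d_{p^k}\ll p^{kn}$. Hence $d_c\le c^nC_0^{\#\{p\,:\,p^2\mid c\}}$ for a constant $C_0$. The last factor has bounded mean, and it changes by at most a factor $C_0$ when $c$ is multiplied by a prime power.
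\end{proof}

Fix a nonsingular $A\in V(\Z)$, and let $L=\Z^n$ with the form $A$. The group $G=\SO(A)$ acts on $V$ by $B[g]=g^tBg$. To $B$ in $V_c$ or $V_{c,p}$ we attach the self-adjoint operator $T=A^{-1}B$, its graph $\Lambda_B$, and the form $F_B=c\det(x-yT)$. For $p\nmid\det A$, call $B$ \emph{full at $p$} if $F_B$ is primitive at $p$ and separable, and $L\otimes\Z_p$ is stable under the maximal order of $\Q_p[T]$.

We scale the rational gauge form on $G$ so that, at every place $v$,
\begin{equation}\label{jac}
\int_{V(\Q_v)}\phi(B)\,dB=\int_{h}\ \sum_B\frac1{\#\Stab(B)}\int_{G(\Q_v)}\phi(B[g])\,dg\,dh.
\end{equation}
Here $h$ runs over separable monic polynomials, and $B$ runs over the $G(\Q_v)$-orbits with $\det(x-T)=h$. This is the usual change of variables, as in \cite{BG,Si1,Si2}. The Jacobian is a unit on $\{\Delta\ne0\}$, so it is a rational constant times a power of $\Delta$, and the power is zero by homogeneity.

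By \S\ref{s2}, the $\mathrm O(A)(\Q_v)$-orbits over $h$ correspond to the $\alpha$ with $q_\alpha\simeq A$. Each contributes $2/\#K_v^\times[2]$ to $\sum1/\#\Stab$. Every $\Z_p$-lattice has an automorphism of determinant $-1$. So for $p\nmid\det A$ and any measurable set $E$ of forms with leading coefficient $c$, Theorem~\ref{param} and \eqref{jac} give
\begin{equation}\label{vol}
\vol\{B\in V_{c,p}\text{ full}:F_B\in E\}=|c|_p^{-n}\vol G(\Z_p)\int_Em_p(A,F)\,df_1\cdots df_n.
\end{equation}
Since $n\ge3$, we have $\vol G(\Z_p)=1+O(p^{-2})$.

Let $\LG$ be the Lagrangian Grassmannian of $L\oplus L$ over $\Z[1/\det A]$. Consider the open set on which $F_\Lambda$ is nonzero with at least $n-1$ distinct roots, and $x\pi_1-y\pi_2$ has rank at least $n-1$ at every geometric point $(x:y)$. Let $\cE\subset\LG$ be its complement.

\begin{lemma}\label{local}
Let $p>n$ with $p\nmid\det A$, and let $B\in V_{c,p}$ with $F=F_B$ separable.
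\begin{enumerate}
\item[(a)] If $\Lambda_B\bmod p\notin\cE$, then $F$ is primitive and $L\otimes\Z_p$ is free of rank one over $R_F$.
\item[(b)] We have $p^2\nmid\Delta(F)$ if and only if $B$ is full and $\Lambda_B\bmod p\notin\cE$.
\item[(c)] The proportion of $V_{c,p}$ on which $p^2\mid\Delta$ is $O(p^{-2})$ if $p\nmid c$, and $O(p^{-1})$ if $p\,\|\,c$.
\item[(d)] The generic fibre of $\cE$ has codimension at least $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ is primitive, we may use $\SL_2(\Z_p)$ to make $f_0$ a unit. Then $R_F=\Z_p[T]$, and the rank condition says that $T\bmod p$ is cyclic. By Nakayama's lemma this is equivalent to freeness, which proves (a).

If $p^2\nmid\Delta$, then $F\bmod p$ has at least $n-1$ distinct roots and $R_F$ is maximal. So the lattice is free and $B$ is full. Conversely, if the lattice is free and $B$ is full, then $R_F$ is maximal. If in addition $F\bmod p$ has at least $n-1$ roots, tame ramification gives $p^2\nmid\Delta$. This proves (b).

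The bounds in (c) hold for the proportion of forms with leading coefficient $c$ and $p^2\mid\Delta$. All other forms have $m_p=1$. Now compare \eqref{vol} with the bound $\vol V_{c,p}\le|c|_p^{-n}$ from Lemma~\ref{dc}.

By (b) and (c), the part of $\cE$ in the chart $V=\{f_0\ne0\}$ has $O(p^{N-2})$ points over $\mathbb F_p$ for all large $p$. By Lang--Weil, it has codimension at least $2$. The complement of the chart is an irreducible divisor. This divisor is not contained in $\cE$, because $\cE$ is $\SL_2$-invariant and any root of $F_\Lambda$ can be moved to infinity.
\end{proof}

\subsection{Distinguished orbits}\label{dist}

Call $\alpha$ \emph{distinguished} if $\alpha\in\Q^\times f'(\theta)K^{\times2}$. For the trace form, the orthogonal complement of $1,\theta,\dots,\theta^{n-2}$ is $\Q f'(\theta)^{-1}$. So $(K,q_\alpha,T=\theta)$ is distinguished if and only if some $u\neq0$ satisfies
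\begin{equation}\label{krylov}
\langle u,T^ju\rangle=0\qquad(0\le j\le n-2).
\end{equation}
In that case $q_\alpha$ is split, so its signature is $0$ for even $n$ and $\pm1$ for odd $n$. The set $H(F)$ has at most $2\sfs(F)$ distinguished elements. If $K$ has no quadratic subfield, it has exactly $2\sfs(F)$, and they come in pairs $\pm\alpha$. Call $B\in V(\Q)$ \emph{generic} if $F_B$ is irreducible and the associated class $\alpha$ is not distinguished.

\subsection{Density calculations}

Following \cite{Sw}, for odd $n$ and $p\mid f_0$ we call $F$ \emph{squareful} at $p$ if $F/y$ is a constant times a square modulo $p$. In type (I), parts (a) and (c) below are computed in \cite[\S3]{Sw}.

\begin{proposition}\label{dens}
Consider the maximal forms over $\Z_p$, with $f_0$ fixed in type \textup{(I)} and free in type \textup{(II)}.
\begin{enumerate}
\item[(a)] For even $n$, the evenly ramified forms have relative density $\rho_pp^{-n/2}$.
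\item[(b)] For even $n$ and a fundamental discriminant $D$ divisible by $p$, the forms with $K_p(\sqrt D)/K_p$ unramified have relative density $\rho_p|D|_p^{n/2}$.
\item[(c)] In type \textup{(I)} with $n$ and $v_p(f_0)$ odd, the squareful forms have relative density $p^{(1-n)/2}(1+p^{-1})^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
All conditions are invariant under scaling by units, so fixing $f_0$ is the same as fixing $v_p(f_0)$. We use the generalized Dedekind criterion \cite{DDS}. Given $F\bmod p\neq0$, maximality imposes one condition for each repeated irreducible factor $P$. These conditions are independent, and each has probability $1-p^{-\deg P}$. For $P=y$ the condition is $v_p(f_0)=1$. For a maximal form, the multiplicities of the factors are the ramification indices.

Weight each monic polynomial over $\mathbb F_p$ by the probability that a lift is maximal. The generating series of all polynomials, and of squares, are
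\[
\prod_P\frac{1-(t^2/p)^{\deg P}}{1-t^{\deg P}}=\frac{1-t^2}{1-pt},\qquad\prod_P\frac{1-(t^2/p)^{\deg P}}{1-t^{2\deg P}}=\frac{1-t^2}{1-pt^2}.
\]
These are the series we need if $p\nmid f_0$ is fixed. For free $f_0$, include the Euler factor for $P=y$. For fixed $f_0$ divisible by $p$, multiply by $\sum t^j$ over the allowed multiplicities $j$ of $y$. These are all $j\ge1$ if $v_p(f_0)=1$, and only $j=1$ otherwise. In each case the ratio of the coefficients of $t^n$ gives (a) or (c).

For odd $p$, (b) is the same as (a). For $p=2$, condition on even ramification. We must show that $K_2(\sqrt{-1})$ is unramified with probability $2^{-n/2}$, and that each of $K_2(\sqrt{\pm2})$ is unramified with probability $2^{-n}$. By Hensel's lemma, $F$ is a unit times a form monic in $x$ times a form monic in $y$, and the two factors are independent and uniform given their coprime reductions. So we may assume that $f=h^2+2a$, where $h$ is fixed and monic of degree $k$, and $a$ is uniform of degree $<2k$ and prime to $h$ modulo $2$.

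A unit has an unramified square root if and only if it is a square modulo $4$. Also, squaring injects $(\cO_2/2)^\times$ into $(\cO_2/4)^\times$, and $\cO_2/2=\mathbb F_2[x]/(h^2)$.

A square root of $-1$ modulo $4$ has the form $1+hw$, where $aw^2+hw+1\equiv0\pmod2$. It exists if and only if $a\equiv z^2+hz\pmod 2$ for a unit $z$. The map $z\mapsto z^2+hz$ injects $\mathbb F_2[x]/(h)$ into $\mathbb F_2[x]/(h^2)$, so the probability is $2^{-k}$.

Finally, $\pm2$ lies in the square class of $\mp a$. This is a square modulo $2$ with probability $2^{-k}$. Given $a\bmod2$, the ring $\cO_2/4$ is determined, and $2^k$ of the $2^{2k}$ lifts of a square unit are squares. So the probability is $2^{-2k}$.
\end{proof}

\section{Proofs of the main results on class group statistics}\label{s4}

Replacing $F$ by $-F$, we may assume that $f_0>0$. We write $o^*(W)$ for a quantity $E$, depending on an auxiliary parameter $M$, such that $\lim_{M\to\infty}\limsup_{X\to\infty}|E|/W=0$. For fixed $R$, let
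\[
\cB_R=\{B\in V(\Q):\den(B)\le RY,\ \max|B_{ij}|\le RZ\}.
\]
By Lemma~\ref{dc}, $\#\cB_R\ll W$, and $O(W/p^k)$ of its elements have $p^k\mid\den(B)$.

\subsection{Counting forms}

For a separable integral form, let $\sfe^*(F)=2^j$, where $j$ is the number of primes modulo which $F$ is a nonzero constant times a square. Every evenly ramified prime has this property, because the norm form of $\cO_p/\mathfrak b^2$ is the square of that of $\cO_p/\mathfrak b$. So $\sfe\le\sfe^*$, and any product of masses $m_p(A,F)$ over distinct primes is $O(\sfe^*(F))$.

\begin{lemma}\label{forms}
Consider the separable integral forms with $f_0>0$ that satisfy \eqref{region}.
\begin{enumerate}
\item[(a)] We have $\sum\sfe^*(F)^2\ll W$.
\item[(b)] Given a partition of $n$, all but $o^*(W)$ of the forms have that factorization type modulo some prime $\ell\le M$ with $\ell\nmid2f_0\Delta$. In particular, all but $o(W)$ have Galois group $S_n$.
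\item[(c)] Only $O(W/M)$ of the forms are imprimitive at a prime $p>M$, or have $p^2\mid\Delta$ for a prime $p\in(M,X^{1/2}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $\Omega$ to a box and fix $f_0$. Each other coefficient then ranges over an interval of length at least $X$.

(a) We may take $n$ even. The $j$ primes divide $\Delta=X^{O(1)}$. So for a large constant $k$, the product $d$ of the smallest $\lfloor j/k\rfloor$ of them is at most $X$. Each squarefree $d\le X$ arises for $O(Wd^{-n/2})$ forms. The sum is therefore $\ll W\prod_p(1+4^kp^{-2})$.

(b) For large $\ell\nmid f_0$, a proportion $\gg1$ of the residue classes modulo $\ell$ has the given type. Sieve by $k$ primes larger than $k^2$, discarding the proportion $O(1/k)$ of $f_0$ divisible by one of them. Then let $k\to\infty$.

(c) Each prime accounts for $O(W/p^2)$ forms.
\end{proof}

\subsection{Counting rational symmetric matrices}

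For $S\in V(\R)$, let $\|S\|=\det(1+S^2)^{1/2}$. This is the length of the vector of all minors of $S$. It changes by a bounded factor when a bounded matrix is added to $S$. The integral $\int_{V(\R)}\|S\|^{-n-1}dS$ converges, since it is the volume of the compact manifold $\LG(\R)$.

\begin{lemma}\label{cell}
Let $\tau=\operatorname{diag}(\tau_i)$ with $\tau_i>0$, and let $E=\{(i,j):i\le j,\ \tau_i\tau_j\ge1\}$. The number of $S\in V(\Q)$ supported on $E$ with $\den(S)\|\tau^{-1}S\tau^{-1}\|\le Q$ is $O\big(Q^{n+1}\prod_E\tau_i\tau_j\big)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{dc}, the unit cube around $S_0\in\R^E$ contains $O(Q^{n+1}\|\tau^{-1}S_0\tau^{-1}\|^{-n-1})$ such points. Integrate over $S_0$. The integral of $\|S\|^{-n-1}$ over $\R^E$ converges, as we see by thickening $\R^E$ by a unit cube in the other coordinates.
\end{proof}

\begin{lemma}\label{equi}
There is a constant $\kappa\in(0,1)$ with the following property. Let $\phi\in C_c^\infty(V(\R))$ and $m,c\ge1$. Let $c'$ be the largest divisor of $c$ prime to $m$. Let $\Psi\colon\prod_{p\mid m}V_{c,p}\to[0,1]$ be invariant under translation by $m\prod_{p\mid m} V(\Z_p)$, with mean $\bar\Psi$. Then
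\[
\sum_{B\in V_c}\phi(B/Z)\Psi(B)=d_cZ^N\Big(\bar\Psi\int\phi+O_\phi\big(m^{N+2}Z^{-1}c'^{-\kappa}\big)\Big).
\]
\end{lemma}

\begin{proof}
We first show that, for a nonzero integral linear form $h$ on $V$, the mean of $e^{2\pi ih(B)}$ over $V_c/V(\Z)$ is $O(|h|c^{-\kappa})$.

The group $\SL_n(\Z)$ acts absolutely irreducibly on $V(\Q)$. By Burnside's theorem, the maps $B\mapsto B[g]-B$ span a nonzero two-sided ideal of $\operatorname{End}V(\Q)$, hence all of it. Choose finitely many $g$ that suffice. Write them as products of elementary matrices, interpolate the entries, and rescale the variable. This gives $g(t)\in\SL_n(\Z[t])$ such that the nonconstant coefficients of $B\mapsto B[g(t)]$ span $\operatorname{End}V(\Q)$.

Each $B\in V_c$ has order at least $c^{1/n}$ modulo $V(\Z)$. So the nonconstant coefficients of $P(t)=h(B[g(t)])$ have least common denominator $q\gg c^{1/n}/|h|$. By Hua's bound \cite[Theorem 7.1]{Va}, the mean of $e^{2\pi iP(t)}$ over $t\bmod q$ is $O(q^{-1/(2\deg P)})$. Since each $g(t)$ permutes $V_c/V(\Z)$, the claim follows.

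Now, the $B\in V_c$ in one of the cosets on which $\Psi$ is constant form a set $B_0+mV_{c'}$, with $B_0\in V(\Z[1/m])$. Apply Poisson summation, using the claim and the bound $\hat\phi(\xi)\ll|\xi|^{-N-2}$. The sum of $\phi(B/Z)$ over this set is
\[
d_{c'}(Z/m)^N\Big(\int\phi+O_\phi\big((m/Z)^{N+2}c'^{-\kappa}\big)\Big).
\]
There are $m^Nd_c/d_{c'}$ cosets, and the lemma follows.
\end{proof}

\begin{lemma}\label{thin}
Only $o(W)$ elements of $\cB_R$ are non-generic, or lie on a fixed proper subvariety of $V$.
\end{lemma}

\begin{proof}
Suppose that, for every large prime $\ell$, a set avoids a compact open subset of $V(\Z_\ell)$ of measure $\gg1$. Sieving as in Lemma~\ref{forms}(b), by means of Lemma~\ref{equi}, shows that it has $o(W)$ points in $\cB_R$. This applies to proper subvarieties. By \eqref{vol}, it applies to the $B$ with $F_B$ reducible, since these avoid the forms that are irreducible modulo $\ell$. For distinguished $B$, use the forms with $n$ distinct roots in $\mathbb F_\ell$. Each has $2^{n-1}$ classes $\alpha$ with $L_\alpha\simeq A$. These have equal weight in \eqref{jac}, and at most two of them lie in $\Q_\ell^\times f'(\theta)K_\ell^{\times2}$.
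\end{proof}

\subsection{Cutting off the cusp}

\begin{proposition}\label{cusp}
Fix a nonsingular $A\in V(\Z)$ and $C>0$. There is an integrable function $\Phi$ on $G(\Z)\backslash G(\R)$ such that, for all $Y,Z\ge1$,
\[
\#\{B\text{ generic}:\den(B)\,\|B[g]/Z\|\le CY\}\le\Phi(g)W.
\]
\end{proposition}

\begin{proof}
\emph{Reduction theory.} The quotient is covered by finitely many Siegel sets \cite{Bo}, which we describe as follows. Let $r$ be the Witt index of $A$ over $\Q$. Each set comes with a rational basis $e_1,\dots,e_n$. The pairs $(e_i,e_{n+1-i})$ for $i\le r$ span mutually orthogonal hyperbolic planes, and the remaining vectors are an orthogonal basis of their complement. The norm $u\mapsto|g^{-1}u|$ is comparable to the one for which the $e_i$ are orthogonal of lengths $\exp(a_i)$, where
\[
a_1\le\dots\le a_n,\qquad a_{n+1-i}=-a_i,\qquad a_i=0\quad(r<i\le n-r).
\]
Write $x_-=\max(-x,0)$. The image of Haar measure is $\ll e^{-\delta}\,da$, where $\delta=\sum_{i<j}(a_i+a_j)_-$.

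Let $z=\log Z$. Give $(e_i,0)$ the weight $a_i+z/2$ and $(0,e_i)$ the weight $a_i-z/2$. Make these $2n$ vectors orthogonal, with length the exponential of the weight. After a fixed rescaling they form a symplectic basis, in which dual vectors have opposite weights. The lattice they span is commensurable with $L\oplus L$. So its intersection with each $\Lambda=\Lambda_B$ being counted has covolume $O(YZ^{n/2})$.

\emph{Schubert cells.} Order the basis by weight, breaking ties so that duality reverses the order. Put $\Lambda$ in reduced echelon form, taking the largest basis vector in each row as its leading term. Let $x_1<\dots<x_n$ be the leading terms, and let $\lambda_1\le\dots\le\lambda_n$ be their weights. By isotropy, no two $x_i$ are dual. Hence $\Lambda$ has a basis $x_i+\sum_jS_{ij}y_j$, where $y_j$ is dual to $x_j$ and $S\in V(\Q)$. Moreover $S_{ij}=0$ unless $\lambda_i+\lambda_j\ge0$.

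With $\tau_i=\exp\lambda_i$, the covolume is $\asymp\den(S)\|\tau^{-1}S\tau^{-1}\|\prod\tau_i$. We have $\prod_{i\le j}\tau_i\tau_j=\prod\tau_i^{n+1}$ and $(YZ^{n/2})^{n+1}=W$. So Lemma~\ref{cell} bounds the number of $\Lambda$ with given leading terms by
\[
O(We^{\nu}),\qquad\text{where }\nu=\sum_{i\le j}(\lambda_i+\lambda_j)_-.
\]

It suffices to prove that $\delta-\nu\gg|a|$ for generic $B$. For fixed $B$, the function $\delta-\nu$ of $(a,z)$ is linear on each cone of a finite polyhedral subdivision. Only finitely many such functions occur. By considering extremal rays, it is enough to show that $\nu\le\delta$, with equality only if $a=0$.

\emph{The inequality.} Let $L(t)$ be the span of the $e_j$ with $a_j\le t$. The first $i$ echelon vectors give a rational subspace $U$ of dimension $i$ with
\[
U\subset L(\lambda_i-z/2),\qquad U+TU\subset L(\lambda_i+z/2).
\]
Since $F_B$ is irreducible, $\dim(U+TU)>i$ when $i<n$. Therefore
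\begin{equation}\label{lam}
\lambda_i\ge a_i+z/2\quad(i\le n),\qquad\lambda_i\ge a_{i+1}-z/2\quad(i<n).
\end{equation}
It follows that $\lambda_i+\lambda_n\ge0$, and that $\lambda_i+\lambda_j\ge a_i+a_{j+1}$ for $i\le j<n$. Summing gives $\nu\le\delta$.

\emph{The case of equality.} Suppose that $\nu=\delta$ and $a_1<0$. Then
\begin{equation}\label{eqcase}
\lambda_i=a_i+z/2\ \text{ and }\ \lambda_j=a_{j+1}-z/2\qquad\text{whenever $i\le j<n$ and $a_i+a_{j+1}<0$.}
\end{equation}

First let $z>0$. Taking $i=1$ and using \eqref{lam}, we get $a_{j+1}-a_j\ge z$ whenever $a_{j+1}\le0$. So the $a_j$ are distinct. Taking $i=j<n/2$ now gives $TL(a_j)\subset L(a_{j+1})$. Hence $T^je_1\in L(a_{j+1})$ for $j<n/2$. As $\langle e_i,e_j\rangle=0$ for $i+j\le n$, the vector $e_1$ satisfies \eqref{krylov}.

Now let $z=0$. Taking $i=j=1,2,\dots$ in \eqref{eqcase} gives $a_1=\dots=a_{\lceil n/2\rceil}<0$. So $n=2k$ is even, and $P=L(a_1)$ is isotropic of dimension $k$. Also $\lambda_{k-1}=a_1$, so $P\cap T^{-1}P$ has codimension at most one in $P$. Each of the successive conditions $Tu\in P,\dots,T^{k-1}u\in P$ on $u\in P$ then lowers the dimension by at most one. A nonzero solution $u$ satisfies \eqref{krylov}.

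In both cases $B$ is distinguished, a contradiction.
\end{proof}

For a $G(\Z)$-invariant set $\cS$ of generic matrices, let $\cN_A(\cS)$ be the number of orbits for which $F_B$ satisfies \eqref{region}, each weighted by $1/\#\Stab_{G(\Z)}(B)$. Choose a continuous compactly supported $w\ge0$ on $[0,\infty)$ that equals $1$ on a long initial interval. For $u>0$, put
\[
\phi(u,S)=\mathbf 1_\Omega\big(u\det(x-yA^{-1}S)\big)\,\frac{w(u\|S\|)}{\int_{G(\R)}w(u\|S[g]\|)\,dg}.
\]
The denominator is finite and continuous where $\Delta\neq0$, since $G(\R)$ acts properly there. It is also $\gg1$ when the form lies in $\Omega$. To see this, diagonalize $A$ over $\R$ with entries $\pm1$. Each orbit contains a normal operator, made of blocks of size $1$ and $2$. For this representative, $u\|S\|\asymp u\prod(1+|\theta_i|^2)^{1/2}$, where the $\theta_i$ are the roots. This is comparable to the Mahler measure of the form, which is bounded on $\Omega$. Thus $\phi$ is bounded, and unfolding gives
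\begin{equation}\label{avg}
\cN_A(\cS)=\int_{G(\Z)\backslash G(\R)}\sum_{B\in\cS}\phi\big(\den(B)/Y,\,B[g]/Z\big)\,dg.
\end{equation}

By Proposition~\ref{cusp}, restricting $g$ to a large compact set changes \eqref{avg} by an arbitrarily small multiple of $W$. On that set, the proof of Lemma~\ref{cell} bounds the terms with $\den(B)<\epsilon Y$ by $O\big(W\int\min(\epsilon,\|S\|^{-1})^{n+1}dS\big)$, which is also small. The remaining $B$ lie in some $\cB_R$. In particular,
\begin{equation}\label{transfer}
\#(\cS\cap\cB_R)=o(W)\text{ for every }R\quad\Longrightarrow\quad\cN_A(\cS)=o(W),
\end{equation}
and likewise with $o^*$. Here $\cS$ may depend on $Y$, $Z$, and $M$.

\subsection{Sieving to square roots of the inverse different of $\cO_K$}

Put $\eta=\kappa/(2N+7)$, and call a prime \emph{large} in this subsection if it exceeds $X^\eta$. We first prove a geometric sieve on $\LG$.

\begin{proposition}\label{geo}
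Only $o(W)$ matrices $B\in\cB_R$ have $\Lambda_B\bmod p\in\cE$ for some large $p$.
\end{proposition}

\begin{proof}
We use $(u,v)\mapsto(u,Av)$ to identify $\Lambda_B$ with the graph of $B$ in the standard symplectic lattice $\Z^{2n}$. A primitive isotropic sublattice $U$ of rank $n-1$ defines a \emph{line} $\mathbb P(U^\perp/U)$ in $\LG$. The lines through $\Lambda$ are parametrized by $\mathbb P(\Lambda^*)$.

\emph{Choice of a line.} Put $\cE_0=\cE$. Let $\cE_{i+1}$ be the closed set of points all of whose lines lie in $\cE_i$. Any two Lagrangians over a field are joined by a chain of at most $n$ lines, so $\cE_n$ is empty modulo large primes.

Consider a line of height $X^{O(1)}$ that misses $\cE$ over $\overline\Q$. Call a point on it \emph{marked} if, for some large $p$ and some $i$, the point reduces into $\cE_i$ modulo $p$ while the line does not. Such a $p$ divides a nonzero resultant of size $X^{O(1)}$, formed from the restrictions to the line of the equations of $\cE$. So the marked points of a line lie in $O(1)$ residue classes modulo $O(1)$ large primes.

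By Lemma~\ref{local}(d), the lines meeting $\cE_{\overline\Q}$ form a family of dimension at most $N+n-3$, while the family of all lines has dimension $N+n-2$. So for $\Lambda$ outside a fixed proper subvariety, the lines through $\Lambda$ that meet $\cE_{\overline\Q}$ lie in a hypersurface of $\mathbb P(\Lambda^*)$. We discard that subvariety by Lemma~\ref{thin}.

If $\Lambda\bmod p\in\cE$, then $\Lambda\bmod p\in\cE_i\smallsetminus\cE_{i+1}$ for some $i$. The lines through it that lie in $\cE_i$ are contained in a hypersurface modulo $p$. Both hypersurfaces have bounded degree, since they come from finitely many fixed algebraic families. A bounded grid is not covered by them. Hence, for any $\Z_{(p)}$-basis of $\Lambda^*\otimes\Z_{(p)}$, some nonzero vector $b\in\Z^n$ of bounded size defines a line on which $\Lambda$ is marked.

Let $\epsilon>0$ be a small constant, to be chosen in Case 2.

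\emph{Case 1: $Z\ge X^\epsilon$.} Write $c=\den(B)$. If $p\nmid c$, use the basis coming from the standard basis of $\Z^n$. The line defined by $b$ is then $B+tbb^t$. For each of the $O(1)$ vectors $b$, the set $\cB_R$ is covered by $O(W/Z)$ progressions $B+\Z bb^t$. Each has $O(ZX^{-\eta}+1)$ marked points in $\cB_R$. The total is $o(W)$.

The $B$ with $p^2\mid c$ for a large $p$ number $O(WX^{-\eta})$. Finally, each $c$ has $O(1)$ large prime factors $p\,\|\,c$. On a class $B+V(\Z)$, reduction into $\cE$ modulo $p$ is given by polynomial congruences of bounded degree. So it holds either identically, or for a proportion $O(p^{-1}+Z^{-1})$ of the points of the class in $\cB_R$. By Lemma~\ref{local}(b,c), it holds identically on a proportion $O(1/p)$ of the classes. Again the total is $o(W)$.

\emph{Case 2: $Z<X^\epsilon$.} Put $Q=YZ^n$. Then $X\le Q\le X^n$ and $Q^{n+1}\le WX^{N\epsilon}$, and each $\Lambda$ has Euclidean covolume $O(Q)$. It suffices to bound our count by $O(Q^{n+1-\beta})$, with $\beta>0$ independent of $\epsilon$.

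The anticanonical height zeta function of a flag variety converges for $s>1$ \cite{FMT}. For $\operatorname{Sp}_{2n}$ this gives two bounds, valid for every $\epsilon'>0$. There are $O(\prod Q_k^{2+\epsilon'})$ complete primitive isotropic flags $U_1\subset\dots\subset U_n$ with $\covol U_k\le Q_k$. There are $O(P^{n+2+\epsilon'})$ primitive isotropic $U$ of rank $n-1$ with $\covol U\le P$.

The flag of successive minima of $\Lambda$ has $\covol U_k\ll Q^{k/n}$. So only $O(Q^{n+1-\beta})$ of our Lagrangians contain a nonzero vector shorter than $Q^{1/n-\beta}$. For the others, $\Lambda^*$ has a basis of vectors of length $O(Q^{\beta-1/n})$. With this basis, $\Lambda$ is marked on a line with $\covol U\ll P:=Q^{1-1/n+\beta}$.

The lattice $U^\perp/U$ has rank $2$ and covolume $1$. The quotient $\Lambda/U$ is generated by a primitive vector of length $O(Q/\covol U)$, lying in one of $O(1)$ sublattices of index greater than $Q^{\eta/n}$. There are $O(1+Q^{2-\eta/n}(\covol U)^{-2})$ such vectors. Summing over $U$ gives
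\[
O\big(P^{n+2+\epsilon'}+Q^{2-\eta/n}P^{n+\epsilon'}\big)=O\big(Q^{n+1-\eta/n+O(\beta+\epsilon')}\big).
\]
This suffices when $\beta$ and $\epsilon'$ are small.
\end{proof}

Let $\cF_{\rm big}$ be the set of primitive irreducible forms satisfying \eqref{region} with $p^2\mid\Delta$ for some large $p$.

\begin{proposition}\label{big}
We have $\#\cF_{\rm big}=o(W)$ and $\sum_{F\in\cF_{\rm big}}\#H(F)=o(W)$.
\end{proposition}

\begin{proof}
Let $F\in\cF_{\rm big}$. A non-distinguished $\alpha\in H(F)$ gives a generic orbit, full at every prime, for one of finitely many unimodular $A$. By Lemma~\ref{local}(b), this orbit reduces into $\cE$ modulo a large prime. By Proposition~\ref{geo} and \eqref{transfer}, there are $o(W)$ such pairs $(F,\alpha)$. Each $F$ has at most $2\sfe(F)$ distinguished classes. So by Lemma~\ref{forms}(a) and Cauchy--Schwarz, the second assertion follows from the first.

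It remains to count the $F\in\cF_{\rm big}$ for which all of $H(F)$ is distinguished. Since $H(F)$ is nonempty, we then have $\Sel(K)\subset\Q^\times K^{\times2}/K^{\times2}$. So every unramified quadratic extension of $K$ has the form $K(\sqrt D)$. By Lemma~\ref{forms}(b), at a cost of $o^*(W)$ we may assume that some prime $\ell\le M$ with $\ell\nmid2f_0\Delta$ splits as $\mathfrak l_1\cdots\mathfrak l_n$ in $K$.

Every quadratic character of $\Cl(K)$ is now trivial on $\mathfrak l_1\mathfrak l_2$, and it is trivial on $\fd$ by \eqref{hecke}. Hence there are $\alpha$ and an $\cO_K$-ideal $I$ with $\alpha\fd I^2=\mathfrak l_1\mathfrak l_2$. The class $\alpha$ is not distinguished, as we see by comparing its valuations at $\mathfrak l_1$ and $\mathfrak l_3$. The lattice $(I,q_\alpha)$ is integral of determinant $\pm\ell^2$, so it lies in one of $O_M(1)$ classes $A$. Multiplication by $\theta$ gives a generic $B$ that is integral at $\ell$, has $F_B=F$, and is full away from $\ell$. As before, there are $o(W)$ such orbits for each $A$. Now let $M\to\infty$.
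\end{proof}

\begin{proposition}\label{tail}
Let $A$ be unimodular. Let $\cS$ be the set of generic $B$ that are full at every $p\le M$ and have $p^2\mid\Delta(F_B)$ for some $p>M$. Then $\cN_A(\cS)=o^*(W)$.
\end{proposition}

\begin{proof}
In $\cB_R$, discard the $O(W/M)$ matrices with $p^2\mid\den(B)$ for some $p>M$. Let $M<p\le X^\eta$. Adding an element of $p^2V(\Z_p)$ to $B$ does not change the Pl\"ucker coordinates modulo $p^2$. So we may apply Lemma~\ref{equi} with $m=p^2$. By Lemma~\ref{local}(c), the number of remaining $B\in\cB_R$ with $p^2\mid\Delta$ is
\[
\ll Z^N\sum_{c\le RY}d_c\big(p^{-2}+p^{-1}\mathbf 1_{p\mid c}+p^{2N+5}Z^{-1}c^{-\kappa}\big)\ll W\big(p^{-2}+p^{2N+5}X^{-\kappa}\big).
\]
The sum over $p$ is $o^*(W)$. By \eqref{transfer}, we may discard these orbits, and also those of Proposition~\ref{geo}.

For each remaining $B$, Lemma~\ref{local} shows that $F=F_B$ lies in $\cF_{\rm big}$. It also shows that $B$ is full outside the $O(1)$ large primes with $p^2\mid\Delta(F)$, and that at those primes $L\otimes\Z_p$ is free over $R_p=R_F\otimes\Z_p$.

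Fix $F$. The parities of the valuations of $\alpha$ are prescribed outside $O(1)$ primes of $K$. So there are $O(\#\Sel(K))=O(\#H(F))$ choices for $\alpha$. Given $\alpha$, the lattice is determined wherever it is full. At each other prime it has the form $\beta R_p$, and self-duality determines $\beta^2$ modulo $R_p^\times$. This leaves at most $\#(\cO_p^\times/R_p^\times)[2]\le2^n$ choices. Thus each $F$ accounts for $O(\#H(F))$ orbits, and Proposition~\ref{big} completes the proof.
\end{proof}

\subsection{The final step}\label{final}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $A$ be unimodular. Let $\cS_M$ be the set of generic $B$ that are full at $p$ and have $F_B\in\Sigma_p$ for all $p\le M$. Let $\cS_\infty=\bigcap_M\cS_M$. By Lemma~\ref{local}(b), acceptability, and Proposition~\ref{tail},
\[
\cN_A(\cS_\infty)=\cN_A(\cS_M)+o^*(W).
\]

We evaluate $\cN_A(\cS_M)$ by \eqref{avg}, for fixed $M$. At the cost of an arbitrarily small multiple of $W$, we restrict to $g$ in a compact set, and to denominators $c\ge\epsilon Y$ with bounded valuations at the primes $p\le M$. By Lemma~\ref{thin}, we may then drop the condition of genericity.

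The conditions at $p\le M$ are locally constant in $(c,B)$ away from $\Delta=0$. The function $\phi$ is bounded and now has bounded support. It is the indicator of a semialgebraic set times a function continuous away from $\Delta=0$. So all these weights can be approximated from above and below in $L^1$, uniformly in $c$ and $g$, by finitely many functions to which Lemma~\ref{equi} applies. Its error term is $O(d_cZ^NX^{-\kappa})$, since $c'\gg Y$. The sum over $V_c$ may therefore be replaced by
\[
Z^N\int\phi(c/Y,S)\,dS\cdot\prod_{p\le M}\vol\{B\in V_{c,p}\text{ full}:F_B\in\Sigma_p\}\cdot\prod_{p>M}\vol V_{c,p}.
\]
Lemma~\ref{dc} lets us undo the truncations in this expression.

Let $j_A$ be the number of $\sigma$ such that $\sum\sigma_v$ is the signature of $A$. By \eqref{jac}, the first factor is $c^{-n}2^{1-r_1-r_2}j_A$ times the volume of the slice $f_0=c$ of the region \eqref{region}. The factors at $p\le M$ are given by \eqref{vol}. The $c$ divisible by $p^2$ for some $p>M$ contribute $O(W/M)$. For the other $c$ and all $p>M$, we have $\vol V_{c,p}=|c|_p^{-n}\vol G(\Z_p)(1+O(p^{-2}))$. The powers of $c$ cancel by the product formula. Finally, the integral forms in each slice are equidistributed in residue classes. We obtain
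\begin{equation}\label{count}
\cN_A(\cS_M)=2^{1-r_1-r_2}j_A\tau_A\sum_F\prod_{p\le M}\mathbf 1_{\Sigma_p}(F)\,m_p(A,F)+o^*(W).
\end{equation}
Here $F$ runs over all integral forms satisfying \eqref{region}, and $\tau_A=\vol(G(\Z)\backslash G(\R))\prod_p\vol G(\Z_p)$.

We may replace the sum in \eqref{count} by $\sum_{F\in\cF}\prod_pm_p(A,F)$. Indeed, by \eqref{mp}, Lemma~\ref{forms}(b,c), and Proposition~\ref{big}, the summands differ for only $o^*(W)$ forms. They are $O(\sfe^*(F))$, so Lemma~\ref{forms}(a) and Cauchy--Schwarz apply.

Now let $M\to\infty$, and sum over the $\SL_n(\Z)$-classes of unimodular $A$ of a given signature $b$. Each non-distinguished $\alpha\in H(F)$ of that signature receives total weight $1$, because $L_\alpha$ has two orientations and $(L_\alpha,\theta)$ has two automorphisms. The sum of $\tau_A$ over a genus is the Tamagawa number of $\SO(A)$, which is $2$ \cite{We2}. Hence
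\begin{equation}\label{nondist}
\sum_{F\in\cF}\#\{\alpha\in H(F)\text{ non-distinguished}:\operatorname{sig}q_\alpha=b\}=\sum_{F\in\cF}\ \sum_{\sigma:\,\sum\sigma_v=b}\mu_\sigma(F)+o(W).
\end{equation}

We have $\sum_\sigma\gamma_\sigma=2^{r_1/2}$, and $\sum_\sigma\gamma_\sigma^2=0$ if $r_1>0$. So Proposition~\ref{mass} and \eqref{tsum} give
\[
\sum_\sigma\mu_\sigma=2^{r_1+r_2}\sfg+2\sfe,\qquad\qquad\sum_\sigma\gamma_\sigma\mu_\sigma=2^{n/2}\sfg^++2^{r_1/2}\sfe\quad(r_1>0).
\]
It remains to add the distinguished classes, described in \S\ref{dist}. By Lemma~\ref{forms}(a,b), we may ignore fields with a quadratic subfield in doing so. These classes contribute $2\sfs$ to the first sum in Lemma~\ref{class}. They contribute $2\sfs$ to the second sum if $n$ is even, and $\sqrt2\,\sfs$ if $n$ is odd. Dividing by $2^{r_1+r_2}$ and $2^{n/2}$, respectively, proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{even}--\ref{breen}]
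By Lemma~\ref{forms} and Proposition~\ref{big}, the primitive forms with $p^2\mid\Delta$ for some $p>M$ contribute $o^*(W)$ to $\#\cF$ and to the sums of $\sfg$, $\sfg^+$, $\sfe$, and $\sfs$. So $\#\cF\asymp W$ in both types, and these averages may be computed from local densities, with independent conditions at different primes.

If $R_F$ is maximal at $p$, then $f'(\theta)\fd^{-1}=J^{n-2}$ at $p$. For even $n$ and maximal forms this is a square, so $\sfs=\sfe$. Corollary~\ref{even} follows from Proposition~\ref{dens}(a,b).

Let $n$ be odd and $R_F$ maximal at $p$. Then $J$ is trivial at $p$ if $p\nmid f_0$. Otherwise its $p$-part is $\mathfrak p^{-v_p(f_0)}$, where $\mathfrak p$ is the prime of degree one belonging to the factor $y$ of $F\bmod p$. If $v_p(f_0)$ is even, this is a square. If $v_p(f_0)$ is odd, it is not, and $pJ^{n-2}$ is a square at $p$ exactly when $F$ is squareful at $p$. So for maximal forms, $\sfs=1$ if and only if $F$ is squareful at every $p\mid k$. Proposition~\ref{dens}(c) gives the first part of Corollary~\ref{odd}. For any form, a prime with $p\,\|\,f_0$ and $p\nmid\Delta$ forces $\sfs=0$. In type (II) this has probability $1/p+O(p^{-2})$, so $\Avg\sfs=0$.

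In Corollary~\ref{breen}, the field $K$ is unramified at $\ell$ and no prime is evenly ramified. So $\sfg=\sfe=1$. We have $f'(\theta)\fd^{-1}=\mathfrak cJ^{n-2}$, where $\mathfrak c$ is the conductor of $R_F$. The ideal $\mathfrak c$ has valuation $1$ at the primes above $\ell$ that belong to the double root, and valuation $0$ at the other primes above $\ell$. So $\sfs=0$ if $n$ is even or $\ell\nmid f_0$. The remaining case is covered by Corollary~\ref{odd}.
\end{proof}

Finally, \cite{Sw} allows local conditions that are open with boundary of measure zero. Such a family lies between two of our acceptable families whose densities are arbitrarily close. By positivity and Lemma~\ref{forms}(a), Theorem~\ref{main} holds for it too. When $R_F$ is maximal and $2$ is unramified, the values of $\sfg$, $\sfg^+$, $\sfe$, and $\sfs$ found above turn Theorem~\ref{main} into the statement that \cite[Theorems 3--6]{Sw} hold with equality.

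\end{document}
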